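\documentclass[11pt,letterpaper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newenvironment{claimproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}}{\end{proof}}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bOm}{\boldsymbol{\Omega}}
\newcommand{\ind}{\mathbf{1}}
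\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\setlist[enumerate]{label=\upshape{(\roman*)}}

\title[Partition functions of dense quantum Hamiltonians]{Approximating partition functions of dense quantum Hamiltonians at all temperatures via subspace enumeration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a classical FPRAS for the partition function of dense two-local quantum Hamiltonians at every fixed temperature.
No symmetry or sign structure is assumed, and the temperature may lie at or below a phase transition.
At low temperatures, the known polynomial-time algorithms for this class estimate the partition function of $n$ qubits only to within a factor $e^{o(n)}$.
Our algorithm also estimates the thermal expectation of any product observable, and it runs in time $\exp(O(n\log n/d))$ when the interactions of each qubit are spread over $d$ partners.
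The proof carries subspace enumeration from the counting of independent sets in dense bipartite graphs to imaginary-time path integrals.
A dense coupling matrix has bounded threshold rank, and after we enumerate an auxiliary field on its top eigenspace at a constant number of times, the sign problem costs only a polynomial factor.
\end{abstract}

\maketitle

\section{Introduction}

The partition function $Z_\beta(H)=\Tr e^{-\beta H}$ of a local Hamiltonian governs its thermal equilibrium, and estimating it to small relative error is the quantum counterpart of approximate counting~\cite{BCGW22}.
The problem is NP-hard even for classical Hamiltonians of bounded degree at a fixed temperature~\cite{SS12}, so efficient algorithms need structure.
Cluster expansions and zero-freeness methods use a small parameter, such as high temperature or weak interactions~\cite{HMS20,MH21,MW26,SA26}, or closeness to a classical model~\cite{HM23}.
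Markov chain methods use a representation with non-negative weights, which exists for certain ferromagnets~\cite{BG17}.
Other recent algorithms are designed for random ensembles~\cite{DKS26,ZK26}.
For a general Hamiltonian at low temperature, Monte Carlo methods meet the \emph{sign problem}: the weights cancel, and the relative variance is exponential in the number of qubits~\cite{TW05}.

Denseness is a different kind of structure, in which each qubit interacts weakly with a positive fraction of the others.
Dense Hamiltonians include the mean-field models of magnetism together with their inhomogeneous and frustrated versions, and they have phase transitions.
Their ground energy can be approximated using product states~\cite{BH16,GK12}.
Bravyi, Chowdhury, Gosset and Wocjan~\cite{BCGW22} gave a polynomial-time approximation of the free energy of dense two-local Hamiltonians, and Bergamaschi~\cite{Ber23} obtained further results of this kind from regularity lemmas.
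These algorithms make a small additive error \emph{per qubit}, so they determine $Z_\beta(H)$ only up to a factor $e^{o(n)}$.
That accuracy cannot distinguish the weights of coexisting phases.
The recent preprint~\cite{Eq26} treats arbitrary interaction graphs of extensive total strength, a class on which the relative-error problem is hard.

For classical systems, denseness is known to give relative error as well.
Koehler, Lee and Risteski~\cite{KLR22} obtained it for approximately low-rank Ising models by combining a Hubbard--Stratonovich transform with a grid on the outlying eigenspace.
Carlson, Davies, Kolla and Potukuchi~\cite{CDKP23} obtained it for independent sets in dense regular bipartite graphs.
They bound the number of large eigenvalues by a trace computation, list all competing phases through a net on the corresponding eigenspace, and finish with plain sampling.
This use of a net is the subspace enumeration technique developed for Unique Games~\cite{ABS10,Kol10,KT07}.
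To our knowledge it has remained open whether dense \emph{quantum} Hamiltonians admit a relative-error algorithm at low temperature, even on a quantum computer.

\subsection{Main result}

A two-local Hamiltonian on $n$ qubits is a sum $H=\sum_i H_i+\sum_{i<j}H_{ij}$ of Hermitian terms, each acting on the qubits in its subscript.
We write $H_{ji}=H_{ij}$ and call $H$ \emph{normalized} if
\[ \|H_i\|+\sum_{j\ne i}\|H_{ij}\|\le 1\qquad\text{for every }i. \]
It is \emph{$\delta$-dense} if in addition $\|H_{ij}\|\le 1/(\delta n)$ for all $i,j$.
Up to rescaling $\beta$, this covers every family with $\|H_i\|=O(1)$ and $\|H_{ij}\|=O(1/n)$.
An estimate $\hat Z$ of $Z$ has \emph{relative error $\eps$} if $|\log(\hat Z/Z)|\le\eps$.
An FPRAS achieves this with probability at least $3/4$, using time polynomial in $n$ and $1/\eps$.

\begin{theorem}\label{thm:main}
For all $\beta>0$ and $\delta\in(0,1)$ there is a classical FPRAS for $Z_\beta(H)$ on the class of $\delta$-dense two-local Hamiltonians.
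\end{theorem}

The only consequence of denseness that we use is a bound on
\[ \Gamma(H):=\sum_{i<j}\|H_{ij}\|^2 . \]

\begin{theorem}\label{thm:general}
There is a classical randomized algorithm with the following guarantee.
Given a normalized two-local Hamiltonian $H$ on $n\ge 2$ qubits, $\beta\ge1$, $\eps\in(0,1]$, and a tensor product $F$ of one-qubit operators with $\|F\|\le1$, it runs in time
\[ n^{O(\beta^2+\beta^4\Gamma(H))}\,\eps^{-O(1)} . \]
With probability at least $3/4$, it outputs $Z_\beta(H)$ to relative error $\eps$ and $\Tr(Fe^{-\beta H})/Z_\beta(H)$ to additive error $\eps$.
\end{theorem}

If $H$ is normalized and every $\|H_{ij}\|$ is at most $1/d$, then $\Gamma(H)\le n/(2d)$.
At fixed $\beta$ and $\eps$ the running time is then $\exp(O(n\log n/d))$, which is subexponential once $d=\omega(\log n)$.
In Section~\ref{sec:conclusion} we explain why the exponent is likely to be optimal up to the logarithm.
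The observable $F$ may be, for example, a Pauli string of any weight.
We have not tried to optimize the constants, which are large.

The plan of the proof is that of~\cite{CDKP23}: bound the threshold rank, enumerate a net, and sample.
What we sample is an auxiliary-field path integral~\cite{BSS81,HC04} whose contour is shifted by a mean field, a standard device in computational physics~\cite{RCN97}.
The closest classical result is~\cite{KLR22}.
Two things separate our setting from it.
The weights are complex, so there is no distribution from which a Markov chain could sample.
Moreover, because the interactions do not commute, the auxiliary field is a white noise in imaginary time.
It is therefore infinite-dimensional even when the coupling matrix has rank one.

Our main technical contribution is a second-moment bound showing that it suffices to enumerate the averages of this noise over $O(\beta^2)$ time intervals.
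Its proof uses conjugation by exponential weights in the manner of Combes and Thomas~\cite{CT73}, a step-by-step estimate of Schatten norms as in the study of random matrix products~\cite{HNTW22}, and a comparison with a classical model that is related to Lieb's bound~\cite{Lie73} and to the measurement argument of Brand\~ao and Harrow~\cite{BH16}.

\section{Overview}\label{sec:overview}

We may assume that $\beta\le n$ and $\eps\ge2^{-n}$, as explained in Section~\ref{sec:algorithm}.
We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the Schatten $p$-norm, and $\re A=(A+A^\dagger)/2$.
A vector $x\in\mathbb{C}^{3n}$ has Euclidean norm $|x|$ and blocks $x_1,\dotsc,x_n\in\mathbb{C}^3$, and matrices are split into $3\times3$ blocks in the same way.
The product $x\cdot y$ is bilinear, without conjugation.

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices, and let $P$ be the vector of all $3n$ one-qubit Pauli operators.
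Up to an explicit multiple of the identity, $-\beta H$ equals
\[ G:=h\cdot P+\tfrac12P^\T JP, \]
where $h$ is real and $J$ is real symmetric with blocks $J_{ii}=0$.
The squares of the Pauli coefficients of a Hermitian operator sum to at most its squared norm, so
\begin{equation}\label{eq:bounds}
|h_i|\le\beta,\qquad \sum_j\|J_{ij}\|\le\beta,\qquad \|J\|\le\beta,\qquad \gamma:=1+\|J\|_2^2\le1+2\beta^2\Gamma(H).
\end{equation}
Our task is to estimate $Z:=\Tr e^G$ and $\Tr(Fe^G)$.
Note that $Z\ge2^n$ because $G$ is traceless.

The first step is to separate the large positive eigenvalues of $J$.
Fix $\kappa=10^{-3}$ and an orthonormal eigenbasis of $J$.
To an eigenvector $e$ with eigenvalue $\lambda$ associate the vector $\sqrt\lambda\,e$, which is imaginary if $\lambda<0$.
Let $V$ have as columns the $r$ such vectors with $\lambda>\kappa$, and let $W$ have the others.
Then $V$ is real, and
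\begin{equation}\label{eq:split}
J=VV^\T+K,\qquad K:=WW^\T\preceq\kappa I,\qquad WW^\dagger=|K|,
\end{equation}
where $|K|=(K^2)^{1/2}$.
Since the squared eigenvalues of $J$ sum to less than $\gamma$, we have
\begin{equation}\label{eq:rank}
r\le\gamma/\kappa^2,\qquad \|V\|_2^2\le\gamma/\kappa,\qquad \|K\|_2^2\le\gamma,\qquad \|V\|^2\le\beta,\qquad\|K\|\le\beta .
\end{equation}
In particular, the threshold rank $r$ is bounded when $H$ is dense.

Next we replace the interactions by noise.
Let $\eta>0$ be a small time step, and let $g\in\R^r$ and $g'\in\R^{3n-r}$ have independent $N(0,\eta)$ entries.
The operator
\[ S(g,g'):=\exp\bigl((\eta h+Vg+Wg')\cdot P\bigr) \]
is a tensor product of $2\times2$ matrices, and its expectation is close to $e^{\eta G}$.
The trace of a product of $1/\eta$ independent copies is thus easy to compute and has mean close to $Z$, but its relative variance can be exponential.
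To reduce the variance we shift the noise by a mean field.
There may be many competing mean fields.
However, once we prescribe a field $\phi\in\R^r$ on the top eigenspace, what remains is a concave problem with a single solution.
Write
\[ \Lambda(w):=\log\Tr e^{w\cdot P}=\sum_i\log(2\cosh|w_i|), \]
so that $\nabla\Lambda(w)$ is the expectation of $P$ in the product state proportional to $e^{w\cdot P}$.

\begin{lemma}\label{lem:meanfield}
Given $\phi\in\R^r$ with $|\phi|\le n^{O(1)}$, we can compute in polynomial time a vector $m\in\R^{3n}$ with all $|m_i|\le1$ and the following properties.
With $w:=h+V\phi+Km$, $\mu:=\nabla\Lambda(w)$, $u:=\phi-V^\T\mu$ and $c:=|\phi|^2+m^\T Km$,
\begin{enumerate}
\item\label{itm:fixed} $|m-\mu|\le1$,
\item\label{itm:field} $|w_i|\le3\beta+|(Vu)_i|$ for every $i$, and
\item\label{itm:variational} $2\Lambda(w)-c\le2\log Z-|u|^2+\beta$.
\end{enumerate}
\end{lemma}

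With $m$, $w$ and $c$ as in the lemma, the shifted step is
\begin{equation}\label{eq:shifted}
S_\phi(g,g'):=\exp\bigl(\eta(w\cdot P-c/2)+(Vg)\cdot P-\phi\cdot g+(Wg')\cdot(P-m)\bigr).
\end{equation}

We divide imaginary time into $L$ intervals of length $\tau$, each made of $M$ steps, and use one value of $\phi$ per interval.
The parameters are
\[ L=\lceil C_0\beta^2\rceil,\quad \tau=\frac1L,\quad R=n^{C_1},\quad \rho=\frac1{4nR},\quad M=\lceil\eps^{-2}n^{C_2}\rceil,\quad \eta=\frac\tau M, \]
where $C_0,C_1,C_2$ are large absolute constants, chosen in this order.
Our net and its cell are
\[ \cE:=\bigl\{\phi\in(\rho/\tau)\mathbb{Z}^r:|\phi|\le R\bigr\},\qquad B:=[0,\rho)^r, \]
so that $|\cE|\le n^{O(r)}=n^{O(\gamma)}$.
(If $r=0$, both sets are a single point.)
Take independent copies $(g_j,g_j')$ of $(g,g')$ and put $\theta_j:=g_1+\dotsb+g_j$.
For $\phi\in\cE$, define the random product operator
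\[ X_\phi:=\ind\{\theta_M\in B\}\,S_\phi(g_1,g_1')\dotsm S_\phi(g_M,g_M'). \]
The indicator assigns to $\phi$ exactly those paths whose average field on the top eigenspace lies in the cell of $\phi$.
The next two lemmas control the bias and the variance.

\begin{lemma}\label{lem:net}
We have $\bigl\|\sum_{\phi\in\cE}\E X_\phi-e^{\tau G}\bigr\|_L\le\eps Z^\tau/(20L)$.
\end{lemma}

Lemmas~\ref{lem:meanfield} and~\ref{lem:net} are proved in Section~\ref{sec:net}.
Below, a bar denotes entrywise complex conjugation.

\begin{lemma}\label{lem:second}
For every $\phi\in\cE$ we have $\bigl\|\E[X_\phi\otimes\overline{X_\phi}]\bigr\|_L\le e^{O(\gamma)}Z^{2\tau}$.
\end{lemma}

This is the main estimate.
In Section~\ref{sec:second} we reduce it to a bound on the free energy of two coupled copies of the system, which we prove in Section~\ref{sec:replicas}.

We use the following standard facts about matrices.
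H\"older's inequality states that $\|AA'\|_s\le\|A\|_p\|A'\|_q$ when $1/s=1/p+1/q$.
For every square matrix $A$ and every $p\ge1$,
\begin{equation}\label{eq:realpart}
\|e^A\|_p\le\|e^{\re A}\|_p,
\end{equation}
see~\cite[Thm.~IX.3.1]{Bha97}.
The Araki--Lieb--Thirring inequality~\cite{Ara90} states that $\Tr(A'AA')^q\le\Tr(A'^qA^qA'^q)$ for $A,A'\succeq0$ and $q\ge1$.
Applied to $NN^\dagger$ and $|A|=(A^\dagger A)^{1/2}$, it gives for all square matrices $A,N$ and all $p\ge2$
\begin{equation}\label{eq:alt}
\|AN\|_p^p\le\Tr\bigl(|A|^p(NN^\dagger)^{p/2}\bigr).
\end{equation}

\section{The algorithm and proof of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:algorithm}

\begin{description}
\item[Input] A normalized Hamiltonian $H$, parameters $\beta\ge1$ and $\eps\in(0,1]$, and a product operator $F$ with $\|F\|\le1$.
\item[Output] Estimates of $Z_\beta(H)$ and $\Tr(Fe^{-\beta H})/Z_\beta(H)$.
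\end{description}

If $\beta>n$ or $\eps<2^{-n}$, then direct diagonalization fits within the stated running time.
Otherwise, compute $V$ and $W$, and choose $\phi_1,\dotsc,\phi_L$ independently and uniformly from $\cE$.
Using independent noise in each factor, compute
\[ \zeta_F:=|\cE|^L\,\Tr\bigl(FX_{\phi_1}\dotsm X_{\phi_L}\bigr). \]
Every operator here is a scalar times a tensor product of $2\times2$ matrices, so one sample takes time $(n/\eps)^{O(1)}$.

Let $Y=\sum_{\phi\in\cE}\E X_\phi$, so that $\E\zeta_F=\Tr(FY^L)$.
Since $\|e^{\tau G}\|_L=Z^\tau$, Lemma~\ref{lem:net} and H\"older's inequality give
\[ \bigl|\E\zeta_F-\Tr(Fe^G)\bigr|\le\|Y^L-e^G\|_1\le\Bigl(\bigl(1+\tfrac{\eps}{20L}\bigr)^L-1\Bigr)Z\le\frac{\eps Z}{10}. \]
For the second moment we use $|\Tr A|^2=\Tr(A\otimes\overline A)$.
By independence, H\"older's inequality and Lemma~\ref{lem:second},
\[ \E|\zeta_F|^2=|\cE|^{L}\Tr\biggl[(F\otimes\overline F)\Bigl(\sum_{\phi\in\cE}\E[X_\phi\otimes\overline{X_\phi}]\Bigr)^L\biggr]\le|\cE|^{2L}e^{O(\gamma L)}Z^2=n^{O(\gamma L)}Z^2 . \]
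By Chebyshev's inequality, the average of $n^{O(\gamma L)}\eps^{-2}$ samples is within $\eps Z/5$ of $\Tr(Fe^G)$ with probability at least $7/8$.
Do this for $F$ and for the identity, and call the results $\hat Z_F$ and $\hat Z_I$.
With probability at least $3/4$, the number $\re\hat Z_I$ estimates $Z$ to relative error $\eps$, and $\hat Z_F/\re\hat Z_I$ is within $\eps$ of $\Tr(Fe^G)/Z$.
Restoring the known constant factor gives $Z_\beta(H)$.
As $\gamma L=O(\beta^2+\beta^4\Gamma(H))$, this proves Theorem~\ref{thm:general}.

A $\delta$-dense Hamiltonian has $\Gamma(H)\le1/(2\delta)$, and for $\beta<1$ we can replace $(\beta,H)$ by $(1,\beta H)$.
Theorem~\ref{thm:main} follows.

We have described the algorithm with exact arithmetic and Gaussian samples.
Outside an event of exponentially small probability, all numbers that occur are at most $\exp((n/\eps)^{O(1)})$ in absolute value.
Since $Z\ge1$, it suffices to round to $(n/\eps)^{O(1)}$ bits.

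\section{Subspace enumeration and mean fields}\label{sec:net}

\begin{proof}[Proof of Lemma~\ref{lem:meanfield}]
For $x$ in the unit ball of $\R^3$, let $s(x)$ be the entropy of the state $(I+x\cdot\sigma)/2$.
Then $-s$ is the convex conjugate of $w\mapsto\log(2\cosh|w|)$, whose Hessian lies between $0$ and $I$.
So $s(x)+|x|^2/2$ is concave, and by~\eqref{eq:split} the function
\[ f(x):=(h+V\phi)\cdot x+\tfrac12x^\T Kx+\sum_is(x_i) \]
is $\tfrac12$-strongly concave on the product of $n$ unit balls.
The entropy has infinite slope at the boundary, so the maximizer $m^*$ is an interior point and satisfies $m^*=\nabla\Lambda(h+V\phi+Km^*)$.
The ellipsoid method finds a feasible $m$ with $f(m)\ge f(m^*)-1/(16\beta^2)$, and then $|m-m^*|\le1/(2\beta)$.
As $\nabla\Lambda$ is $1$-Lipschitz, we get $|m-\mu|\le(1+\beta)|m-m^*|\le1$, which is~\ref{itm:fixed}.

For~\ref{itm:field}, write $w=h+J\mu+K(m-\mu)+Vu$.
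By~\eqref{eq:bounds} and~\ref{itm:fixed}, every block of each of the first three terms has norm at most $\beta$.

For~\ref{itm:variational}, we use the Gibbs variational principle, which bounds $\log Z$ from below by the entropy of any state plus the expectation of $G$ in that state.
The product state proportional to $e^{w\cdot P}$ has entropy $\Lambda(w)-w\cdot\mu$.
Because $J_{ii}=0$, we obtain
\begin{align*}
\log Z&\ge\Lambda(w)-w\cdot\mu+h\cdot\mu+\tfrac12\mu^\T J\mu\\
&=\Lambda(w)-\tfrac c2+\tfrac12|u|^2+\tfrac12(\mu-m)^\T K(\mu-m).
\end{align*}
The last term is at least $-\beta/2$.
\end{proof}

From now on, constants in $O(\cdot)$ are absolute and do not depend on $C_0,C_1,C_2$, except that exponents written as $n^{O(1)}$ may depend on $C_0$ and $C_1$.
We call an operator depending on $(g,g')$ \emph{negligible} if, for each fixed $q$, its operator norm has $L^q$-norm at most $\eta^{3/2}n^{O(1)}$.
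Only boundedly many values of $q$ will be needed.
If $\|A\|\le n^{O(1)}(\eta+|g|+|g'|)$, then
\begin{equation}\label{eq:taylor}
e^A=I+A+\tfrac12A^2+\text{negligible}.
\end{equation}
Indeed, the remainder has norm at most $\|A\|^3e^{\|A\|}$, the vectors $g,g'$ are Gaussian with variance $\eta$ in at most $3n$ dimensions, and $C_2$ is large.

\begin{proof}[Proof of Lemma~\ref{lem:net}]
If $f$ is an entire function of at most exponential growth and $g$ has independent $N(0,\eta)$ entries, then for every complex vector $z$,
\[ \E f(g)=\E\bigl[f(g+\eta z)\,e^{-z\cdot g-\eta z\cdot z/2}\bigr]. \]
For real $z$ this is a change of variables, valid for any integrable $f$, and the complex case follows by analytic continuation.
Shift each $g_j'$ by $\eta W^\T m$ using the complex version, and each $g_j$ by $\eta\phi$ using the real version.
This turns $S$ into the operator $S_\phi$ of~\eqref{eq:shifted}.
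Hence, with $\Pi:=S(g_1,g_1')\dotsm S(g_M,g_M')$,
\[ \E X_\phi=\E\bigl[\ind\{\theta_M\in\tau\phi+B\}\,\Pi\bigr]. \]
The cells $\tau\phi+B$ with $\phi\in(\rho/\tau)\mathbb{Z}^r$ partition $\R^r$.
It remains to bound the contribution of the cells outside $\cE$, and to compare $\E\Pi$ with $e^{\tau G}$.

A point outside the cells of $\cE$ has norm at least $\tau R-\rho\sqrt r\ge\tau R/2$.
Since $\E e^{|\theta_M|^2/(4\tau)}=2^{r/2}$, the probability that $\theta_M$ is such a point is at most $2^{r/2}e^{-\tau R^2/16}$.
By~\eqref{eq:taylor} we have $\|\E SS^\dagger\|\le1+\eta n^{O(1)}$, and therefore $\E\|\Pi\|_2^2\le\exp(n^{O(1)})$, with an exponent that does not depend on $C_1$.
For large $C_1$, the Cauchy--Schwarz inequality gives
\[ \Bigl\|\sum_{\phi\in\cE}\E X_\phi-\E\Pi\Bigr\|_L\le\Bigl\|\sum_{\phi\in\cE}\E X_\phi-\E\Pi\Bigr\|_2\le\frac{2^{-n}}{40L}\le\frac{\eps Z^\tau}{40L}. \]

Next, \eqref{eq:split} gives $\E((Vg+Wg')\cdot P)^2=\eta P^\T JP$.
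So by~\eqref{eq:taylor}, $\E S=e^{\eta G}(I+A)$ for some $A$ with $\|A\|\le\eta^{3/2}n^{O(1)}$.
Expand $\E\Pi=(\E S)^M$ in powers of $A$, and apply H\"older's inequality to each term, using $\|e^{\eta G}\|_{1/\eta}=Z^\eta$.
For large $C_2$ this yields
\[ \|\E\Pi-e^{\tau G}\|_L\le\bigl((1+\|A\|)^M-1\bigr)Z^\tau\le\frac{\eps Z^\tau}{40L}.\qedhere \]
\end{proof}

\section{Bounding the second moment}\label{sec:second}

Fix $\phi\in\cE$ and the quantities $m,w,\mu,u,c$ of Lemma~\ref{lem:meanfield}.
The operator $X_\phi\otimes\overline{X_\phi}$ acts on two copies of the system.
Let $\bP=(P,\overline P)$, where $P$ acts on the first copy and $\overline P$ on the second.
All entries of $\bP$ are Hermitian.
Put $\bw=(w,w)$, $\bfm=(m,m)$, $\bmu=(\mu,\mu)$, and
\[ \bV=\begin{pmatrix}V\\V\end{pmatrix},\qquad \bW=\begin{pmatrix}W\\\overline W\end{pmatrix},\qquad \bK:=\bW\bW^\T=\begin{pmatrix}K&|K|\\|K|&K\end{pmatrix}. \]
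Averaging over $g'$ alone, we have $\E_{g'}[S_\phi\otimes\overline{S_\phi}]=e^{-2\phi\cdot g}\,U(g)$, where
\[ U(g):=\E_{g'}\exp\bigl(\eta(\bw\cdot\bP-c)+(\bV g)\cdot\bP+(\bW g')\cdot(\bP-\bfm)\bigr). \]
Consequently,
\begin{equation}\label{eq:tworeplica}
\E[X_\phi\otimes\overline{X_\phi}]=\E\bigl[\ind\{\theta_M\in B\}\,e^{-2\phi\cdot\theta_M}\,U(g_1)\dotsm U(g_M)\bigr].
\end{equation}
To leading order, $U(g)$ consists of the noise $e^{(\bV g)\cdot\bP}$ and a step of length $\eta$ generated by
\[ \cG:=\bw\cdot\bP-c+\tfrac12(\bP-\bfm)^\T\bK(\bP-\bfm). \]

If all these operators commuted, the noise factors would multiply to $e^{(\bV\theta_M)\cdot\bP}$, which is nearly the identity when $\theta_M\in B$.
To imitate this cancellation, we conjugate by an operator that follows the accumulated noise.
We truncate it on each qubit so that the estimates hold for every path.
For $\xi\in\R^3$, let
\[ k(\xi):=\exp\Bigl(\frac{\xi\cdot\sigma}{\sqrt{1+|\xi|^2}}\Bigr). \]
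The properties we need follow from Taylor's theorem, and are proved in Appendix~\ref{app:deferred}.

\begin{lemma}\label{lem:qubit}
The following hold uniformly in $\xi,z\in\R^3$.
\begin{enumerate}
\item\label{itm:knorm} $\|k(\xi)\|\le e^{|\xi|}$ and $\|k(\xi)k(\xi+z)^{-1}\|\le e^{O(|z|)}$.
\item\label{itm:omega} $k(\xi)\sigma_\alpha k(\xi)^{-1}=\sum_{\alpha'}\Omega_{\alpha\alpha'}\sigma_{\alpha'}$ for a complex matrix $\Omega=\Omega(\xi)$ with
\[ \|\Omega-I\|=O(\min\{|\xi|,1\}),\qquad \bigl\|\tfrac12(\Omega+\overline\Omega)-I\bigr\|=O(\min\{|\xi|^2,1\}). \]
\item\label{itm:noise} Let $\nu=k(\xi)e^{z\cdot\sigma}k(\xi+z)^{-1}$ and $f(\xi,z)=\frac12\log(\nu\nu^\dagger)$.
Then $\|f(\xi,z)\|=O(|z|)$.
Moreover, there is a linear map $A_\xi$ from $\R^3$ to Hermitian matrices, of norm $O(\min\{|\xi|,1\})$, such that $\|f(\xi,z)-A_\xi(z)\|=O(|z|^2)$.
\end{enumerate}
\end{lemma}

For $\theta\in\R^r$ we write $\xi=V\theta\in\R^{3n}$, so that $|\xi|^2\le\beta|\theta|^2$, and we define
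\begin{gather*}
D(\theta):=\bigotimes_ik(\xi_i)\otimes\bigotimes_i\overline{k(\xi_i)},\qquad \cG_\theta:=D(\theta)\,\cG\,D(\theta)^{-1},\\
N(\theta,g):=D(\theta)\,e^{(\bV g)\cdot\bP}D(\theta+g)^{-1}.
\end{gather*}
Conjugation by $D(\theta)$ replaces $\bP$ by $\bOm\bP$, where $\bOm$ is block diagonal with blocks $\Omega(\xi_i)$ and $\overline{\Omega(\xi_i)}$.
The next lemma says that this costs only a quadratic in $\theta$, with no explicit dependence on $n$.
It is proved in Section~\ref{sec:replicas}.

\begin{lemma}\label{lem:free}
For all $\theta\in\R^r$ we have $\log\Tr e^{\re\cG_\theta}\le2\log Z+O(\gamma+\beta^2+\beta^3|\theta|^2)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
We begin with two claims about a single step.

\begin{claim}\label{claim:step}
Uniformly in $\theta$, we have $D(\theta)U(g)D(\theta+g)^{-1}=e^{\eta\cG_\theta}N(\theta,g)+\text{\upshape negligible}$.
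\end{claim}
\begin{claimproof}
The operator $D(\theta)U(g)D(\theta)^{-1}$ is given by the formula for $U(g)$ with $\bOm\bP$ in place of $\bP$.
The entries of $\bOm\bP$ have norm $O(1)$ by Lemma~\ref{lem:qubit}\ref{itm:omega}, so~\eqref{eq:taylor} applies.
Let $A=(\bV g)\cdot\bOm\bP$.
The terms linear in $g'$ have mean zero, and $\E(\bW g')(\bW g')^\T=\eta\bK$.
Hence, up to negligible operators,
\[ D(\theta)U(g)D(\theta)^{-1}=I+\eta\cG_\theta+A+\tfrac12A^2=e^{\eta\cG_\theta}e^A . \]
Now multiply on the right by $D(\theta)D(\theta+g)^{-1}$.
This turns $e^A$ into $N(\theta,g)$.
It also keeps the error negligible, because its norm is at most $\exp(n^{O(1)}|g|)$ by Lemma~\ref{lem:qubit}\ref{itm:knorm}.
\end{claimproof}

\begin{claim}\label{claim:noise}
For every $\theta$, every fixed operator $Y$, and $2\le p\le nL$,
\[ \E_g\|YN(\theta,g)\|_p^2\le\|Y\|_p^2\exp\bigl(O(\eta\gamma+\eta p\beta^2|\theta|^2)+\eta^{3/2}n^{O(1)}\bigr). \]
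\end{claim}
\begin{claimproof}
Write $N=N(\theta,g)$ and $z=Vg$.
Since $N$ is a product operator, $(NN^\dagger)^{p/2}=e^{pQ}$, where $Q$ is the sum over $i$ of $f(\xi_i,z_i)$ acting on qubit $i$ and its conjugate acting on the copy of qubit $i$.
By Lemma~\ref{lem:qubit}\ref{itm:noise} we have $\|Q\|\le n^{O(1)}|g|$ and
\[ Q=\sum_{a=1}^{3n}z_aA_a+Q',\qquad \|Q'\|=O(|z|^2), \]
where the $A_a$ are Hermitian operators that do not depend on $g$, have norm $O(1)$, and satisfy $\sum_a\|A_a\|^2=O(|\xi|^2)$.

By~\eqref{eq:rank}, $\E|z|^2=\eta\|V\|_2^2=O(\eta\gamma)$.
Also, $\beta I-VV^\T$ is positive semidefinite, so the associated quadratic form in the $A_a$ is a sum of squares of Hermitian operators.
It follows that
\[ 0\preceq\E\Bigl(\sum_az_aA_a\Bigr)^2=\eta\sum_{a,b}(VV^\T)_{ab}A_aA_b\preceq\eta\beta\sum_aA_a^2\preceq O(\eta\beta^2|\theta|^2)\,I . \]
Applying~\eqref{eq:taylor} to $pQ$, we find
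\[ \|\E e^{pQ}\|\le1+O(\eta p\gamma+\eta p^2\beta^2|\theta|^2)+\eta^{3/2}n^{O(1)}. \]
By~\eqref{eq:alt} we have $\E\|YN\|_p^p\le\|Y\|_p^p\,\|\E e^{pQ}\|$.
The claim follows from Jensen's inequality on taking the power $2/p$.
\end{claimproof}

We now follow the product in~\eqref{eq:tworeplica} through a decreasing sequence of Schatten exponents.
For $0\le j\le M$, define
\[ Y_j:=U(g_1)\dotsm U(g_j)\,D(\theta_j)^{-1},\qquad \frac1{p_j}:=\frac\tau n+j\eta . \]
We will take $C_0\ge4$, so that $2\le p_j\le nL$ and $p_M\le L$.
Also $Y_0=I$ and $\|Y_0\|_{p_0}^2=4^{2\tau}\le2$.

Condition on $g_1,\dotsc,g_j$.
By Claim~\ref{claim:step}, $Y_{j+1}$ equals $Y_je^{\eta\cG_{\theta_j}}N(\theta_j,g_{j+1})$ plus $Y_j$ times a negligible operator.
H\"older's inequality and~\eqref{eq:realpart} give
\[ \|Y_je^{\eta\cG_{\theta_j}}\|_{p_{j+1}}\le\|Y_j\|_{p_j}\bigl(\Tr e^{\re\cG_{\theta_j}}\bigr)^\eta,\qquad \|Y_j\|_{p_{j+1}}\le4^{n\eta}\|Y_j\|_{p_j}\le2\|Y_j\|_{p_j}. \]
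Combine these with Lemma~\ref{lem:free}, Claim~\ref{claim:noise}, and the triangle inequality in $L^2$.
Since $Z\ge1$, we obtain
\begin{multline*}
\E\bigl[\|Y_{j+1}\|_{p_{j+1}}^2\bigm|g_1,\dotsc,g_j\bigr]\\
\le\|Y_j\|_{p_j}^2\,Z^{4\eta}\exp\Bigl(\eta\cdot O\bigl(\gamma+\beta^2+(\beta^3+p_{j+1}\beta^2)|\theta_j|^2\bigr)+\eta^{3/2}n^{O(1)}\Bigr).
\end{multline*}

Let $\chi_0=0$, and for $j\ge1$ let $\chi_j=|\theta_j|^2/(j\eta)$, which has the chi-squared distribution with $r$ degrees of freedom.
We have $j\eta\le\tau\le1/\beta$ and $j\eta p_{j+1}\le1$.
So there is an absolute constant $C\ge1$, independent of $C_0$, for which the right-hand side is at most $\|Y_j\|_{p_j}^2b_j$, where
\[ b_j:=Z^{4\eta}\exp\bigl(C\eta(\gamma+\beta^2)+C\eta\beta^2\chi_j+\eta\bigr). \]
Here we took $C_2$ large enough to absorb the last error term into $\eta$.
As $b_j$ is determined by $g_1,\dotsc,g_j$, induction gives $\E[\|Y_M\|_{p_M}^2/(b_0\dotsm b_{M-1})]\le2$.

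Choose $C_0=4C$, so that $C\tau\beta^2\le1/4$.
By convexity of the exponential,
\[ \E\exp\Bigl(C\eta\beta^2\sum_{j<M}\chi_j\Bigr)\le\frac1M\sum_{j<M}\E e^{\chi_j/4}\le2^{r/2}. \]
Therefore $\E[b_0\dotsm b_{M-1}]\le e^{O(\gamma)}Z^{4\tau}$, and the Cauchy--Schwarz inequality yields
\[ \E\|Y_M\|_L\le\E\|Y_M\|_{p_M}\le e^{O(\gamma)}Z^{2\tau}. \]

Finally, suppose that $\theta_M\in B$, so that $|\theta_M|\le\rho\sqrt{3n}$.
Then $e^{-2\phi\cdot\theta_M}=O(1)$ by our choice of $\rho$.
Lemma~\ref{lem:qubit}\ref{itm:knorm} also gives $\|D(\theta_M)\|\le\exp(2\sqrt{n\beta}\,|\theta_M|)=O(1)$.
The product in~\eqref{eq:tworeplica} equals $Y_MD(\theta_M)$, so the lemma follows.
\end{proof}

\section{The free energy of two copies}\label{sec:replicas}

We prove Lemma~\ref{lem:free} by comparing the quantum system with a classical one.
Measure each of the $2n$ qubits as follows.
Choose one of its three operators in $\bP$ uniformly at random, say the $\alpha$th, measure it with outcome $s\in\{\pm1\}$, and record the vector $3se_\alpha\in\R^3$.
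Let $x\in\R^{6n}$ be the list of recorded vectors.
Call a polynomial $q(x)$ \emph{multi-affine} if it has degree at most one in each block $x_i$.
For such a polynomial, the operator $q(\bP)$ is unambiguous, and when the state $\varrho$ is measured we have
\begin{equation}\label{eq:unbiased}
\E\,q(x)=\Tr\bigl(\varrho\,q(\bP)\bigr).
\end{equation}

\begin{lemma}\label{lem:measure}
Let $q$ be a real multi-affine polynomial, and let $x$ be obtained by measuring the product state $\omega=e^{\bw\cdot\bP-2\Lambda(w)}$.
Then
\[ \log\Tr e^{\bw\cdot\bP+q(\bP)}\le2\Lambda(w)+\log\E e^{q(x)} . \]
\end{lemma}

\begin{proof}
Write $S(\cdot\|\cdot)$ for relative entropy, and $\pi_\varrho$ for the law of $x$ when $\varrho$ is measured.
By the Gibbs variational principle,
\[ \log\Tr e^{\log\omega+q(\bP)}=\max_\varrho\bigl\{\Tr(\varrho\,q(\bP))-S(\varrho\|\omega)\bigr\}. \]
Measurement does not increase relative entropy~\cite{Lin75}.
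Together with~\eqref{eq:unbiased}, this bounds the expression in braces by $\E_{\pi_\varrho}q-S(\pi_\varrho\|\pi_\omega)$.
That is at most $\log\E_{\pi_\omega}e^q$ by the classical variational principle.
\end{proof}

We also need a form of the Hanson--Wright inequality for independent blocks.
The usual decoupling proof~\cite{RV13} applies, and we include it in Appendix~\ref{app:deferred}.

\begin{lemma}\label{lem:HW}
Let $y$ have independent blocks $y_i\in\R^3$ with $\E y_i=0$ and $|y_i|\le4$.
If $A$ is a real symmetric matrix with $\|A\|\le1/200$, then
\[ \log\E e^{y^\T Ay}=O\Bigl(\|A\|_2^2+\sum_i\|A_{ii}\|\Bigr). \]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Recall that $\xi=V\theta$ and
\[ \cG_\theta=\bw\cdot\bOm\bP-c+\tfrac12(\bOm\bP-\bfm)^\T\bK(\bOm\bP-\bfm). \]
Changing a Hermitian operator by $t$ in norm changes the logarithm of the trace of its exponential by at most $t$.
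We use this to simplify the linear and quadratic terms in turn.

\begin{claim}\label{claim:linear}
$\|\re(\bw\cdot\bOm\bP)-\bw\cdot\bP\|\le|u|^2+O(\beta|\xi|^2)$.
\end{claim}
\begin{claimproof}
The operator in question is $\bw\cdot(\frac12(\bOm+\overline\bOm)-I)\bP$.
By Lemmas~\ref{lem:qubit}\ref{itm:omega} and~\ref{lem:meanfield}\ref{itm:field}, its norm is at most a constant times
\[ \sum_i\min\{|\xi_i|^2,1\}\bigl(3\beta+|(Vu)_i|\bigr)\le3\beta|\xi|^2+|\xi||Vu|\le3\beta|\xi|^2+\sqrt\beta\,|\xi||u| . \]
Now apply the AM--GM inequality to the last term.
\end{claimproof}

The diagonal $3\times3$ blocks of $\bK$ are the blocks $K_{ii}=-(VV^\T)_{ii}$, each appearing twice.
So by~\eqref{eq:rank},
\begin{equation}\label{eq:diagonal}
\sum_i\|\bK_{ii}\|\le2\|V\|_2^2=O(\gamma).
\end{equation}
Let $\bK^\circ$ be $\bK$ with these blocks set to zero.
The polynomial
\[ q(x):=\tfrac12\re\bigl[(\bOm x-\bfm)^\T\bK^\circ(\bOm x-\bfm)\bigr] \]
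is real and multi-affine.
The entries of $\bOm\bP-\bfm$ have bounded norm, so by~\eqref{eq:diagonal} the Hermitian part of the quadratic term of $\cG_\theta$ is within $O(\gamma)$ of $q(\bP)$.

\begin{claim}\label{claim:quadratic}
For $x$ as in Lemma~\ref{lem:measure}, we have $\log\E e^{q(x)}\le O(\gamma+\beta^2+\beta^2|\xi|^2)$.
\end{claim}
\begin{claimproof}
The vector $y:=x-\bmu$ has independent centered blocks of norm at most $4$.
Write $\bOm x-\bfm=y+v$, where $v=(\bOm-I)x+\bmu-\bfm$.
By Lemmas~\ref{lem:qubit}\ref{itm:omega} and~\ref{lem:meanfield}\ref{itm:fixed}, every outcome has $|v|^2=O(1+|\xi|^2)$.

Each eigenvalue $\lambda$ of $K$ gives two eigenvalues $\lambda\pm|\lambda|$ of $\bK$, namely $2\lambda$ and $0$.
Hence $\bK\preceq2\kappa I$, $\|\bK\|\le2\beta$ and $\|\bK\|_2^2\le4\gamma$.
Restoring the diagonal blocks with~\eqref{eq:diagonal} and applying AM--GM, we get
\begin{align*}
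q(x)&\le\tfrac12y^\T\bK y+|v||\bK y|+\beta|v|^2+O(\gamma)\\
&\le\tfrac12y^\T\bK y+\frac\kappa{\beta^2}|\bK y|^2+O(\gamma+\beta^2+\beta^2|\xi|^2).
\end{align*}

Split the spectrum as $\bK=\bK_0-\bK_1$, where $-\bK_1$ is the part with eigenvalues below $-2\kappa$.
Then $\|\bK_0\|\le2\kappa$, $\bK_1\succeq0$, and $\Tr\bK_1\le\|\bK\|_2^2/(2\kappa)=O(\gamma)$.
The two terms involving $y$ sum to at most $y^\T Ay$, where
\[ A:=\tfrac12\bK_0+\frac\kappa{\beta^2}\bK^2 . \]
This matrix satisfies $\|A\|\le5\kappa=1/200$ and $\|A\|_2^2=O(\gamma)$.
Since $\bK_0=\bK+\bK_1$, and since $\bK_1$ and $\bK^2$ are positive semidefinite,
\[ \sum_i\|A_{ii}\|\le\sum_i\|\bK_{ii}\|+\Tr\bK_1+\Tr\bK^2=O(\gamma). \]
Lemma~\ref{lem:HW} now proves the claim.
\end{claimproof}

Combining the two claims with Lemma~\ref{lem:measure} gives
\[ \log\Tr e^{\re\cG_\theta}\le2\Lambda(w)-c+|u|^2+O(\gamma+\beta^2+\beta^2|\xi|^2). \]
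By Lemma~\ref{lem:meanfield}\ref{itm:variational}, the first three terms on the right sum to at most $2\log Z+\beta$.
Since $|\xi|^2\le\beta|\theta|^2$, the proof is complete.
\end{proof}

\section{Concluding remarks and future directions}\label{sec:conclusion}

\begin{enumerate}[wide, labelwidth=!, labelindent=0pt]
\item[1.] The dependence on $\Gamma(H)$ in Theorem~\ref{thm:general} has little room for improvement, as a standard blow-up shows (compare~\cite{JKR19}).
Take a cubic graph on $N$ vertices with maximum cut $\mathrm{OPT}$.
Replace each vertex by $t$ qubits, and each edge by all $t^2$ terms $\sigma_3\otimes\sigma_3/(3t)$ between the two groups.
The result is normalized, with $n=Nt$ and $\Gamma(H)=N/6$.
By multilinearity its ground energy is $E_0=\frac t3(3N/2-2\,\mathrm{OPT})$, and
\[ 0\le\log Z_\beta(H)+\beta E_0\le n\log2 . \]
So a constant-factor estimate of $Z_\beta(H)$ determines $\mathrm{OPT}$ to within $O(N/\beta)$, which is NP-hard for a large constant $\beta$~\cite{AK00}.
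Taking $t$ to be a power of $N$ shows that the problem is NP-hard under the restriction $\Gamma(H)\le n^a$, for every fixed $a>0$.
Likewise, a running time of $2^{o(\Gamma(H))}n^{O(1)}$ for each fixed $\beta$ would give a $2^{o(N)}$-time approximation scheme for Max-Cut on cubic graphs.

\item[2.] Two extensions seem natural.
\begin{itemize}
\item[i.] Is there an FPRAS for dense $k$-local Hamiltonians when $k\ge3$? Lemma~\ref{lem:measure} applies to them unchanged, but Gaussian noise generates only pair interactions.
\item[ii.] Is there one for fermions with bounded hopping terms and dense density--density interactions? The product states in our proof would have to be replaced by Gaussian states.
\end{itemize}

\item[3.] Our estimates of thermal expectations are additive, so they do not directly yield samples from the outcome of measuring every qubit.
We do not know whether such samples can be generated in classical polynomial time at all temperatures, or whether Theorem~\ref{thm:main} can be derandomized.
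\end{enumerate}

\appendix
\section{Deferred proofs}\label{app:deferred}

\subsection{Proof of Lemma~\ref{lem:qubit}}

\begin{proof}
The map $\xi\mapsto\xi/\sqrt{1+|\xi|^2}$ takes values in the unit ball, has bounded derivatives of every order, and has derivative $I$ at the origin.
So $k$ and $k^{-1}$ have norm at most $e^{\min\{|\xi|,1\}}$, their deriv\-a\-tives of each order are bounded on $\R^3$, and $k(\xi)^{\pm1}=I\pm\xi\cdot\sigma+O(|\xi|^2)$.
Part~\ref{itm:knorm} follows from
\[ k(\xi)k(\xi+z)^{-1}=I+\bigl(k(\xi)-k(\xi+z)\bigr)k(\xi+z)^{-1}. \]

For~\ref{itm:omega}, the matrix $k\sigma_\alpha k^{-1}$ is traceless and bounded, so $\Omega$ exists and is bounded.
Moreover,
\[ k(\xi)\sigma_\alpha k(\xi)^{-1}=\sigma_\alpha+[\xi\cdot\sigma,\sigma_\alpha]+O(|\xi|^2). \]
The commutator is anti-Hermitian, so its Pauli coefficients are imaginary.
It therefore does not contribute to $\Omega+\overline\Omega$, and both bounds follow.

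For~\ref{itm:noise}, note that $\nu=I$ and $f=0$ at $z=0$.
Let $A_\xi$ be the derivative of $f$ in $z$ at $z=0$.
Writing $\partial_zk$ for the directional derivative of $k$, we have
\[ A_\xi(z)=\re\bigl[k(\xi)(z\cdot\sigma)k(\xi)^{-1}-\partial_zk(\xi)\,k(\xi)^{-1}\bigr]. \]
As a linear map, $A_\xi$ is bounded, is Lipschitz in $\xi$, and vanishes at $\xi=0$.
This gives the bound on its norm.

For $|z|\le1$, the matrix $\nu\nu^\dagger$ stays in a fixed compact set of positive definite matrices, on which the logarithm is smooth.
So the first two derivatives of $f$ in $z$ are bounded uniformly in $\xi$, and Taylor's theorem gives both remaining estimates.
For $|z|>1$, they follow from $\|f(\xi,z)\|\le\log\max\{\|\nu\|,\|\nu^{-1}\|\}\le|z|+2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:HW}}

\begin{proof}
The diagonal blocks change $y^\T Ay$ by at most $16\sum_i\|A_{ii}\|$, so it suffices to consider the sum over $i\ne j$.
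Let $T$ be a uniformly random set of block indices, and let $A_T$ be the submatrix of $A$ with rows in $T$ and columns outside $T$.
Then
\[ \sum_{i\ne j}y_i^\T A_{ij}y_j=4\,\E_T\bigl[y_T^\T A_Ty_{T^c}\bigr]. \]
By Jensen's inequality, it is enough to bound the exponential moment for each fixed $T$.

Hoeffding's lemma gives $\E e^{v\cdot y}\le e^{8|v|^2}$ for every real vector $v$.
Let $g$ be an independent standard Gaussian vector.
Averaging first over $y_T$ and then over $y_{T^c}$, we obtain
\[ \E e^{4y_T^\T A_Ty_{T^c}}\le\E e^{128|A_Ty_{T^c}|^2}=\E e^{16g^\T A_Ty_{T^c}}\le\E e^{2048|A_T^\T g|^2}=\det\bigl(I-4096A_TA_T^\T\bigr)^{-1/2}. \]
We have $4096\|A_T\|^2\le1/2$, and $(1-t)^{-1/2}\le e^t$ for $0\le t\le1/2$.
So the right-hand side is at most $\exp(4096\|A\|_2^2)$.
\end{proof}

\end{document}
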